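\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Rapid decay and abelian subalgebras]{Rapid decay and the normalizers of abelian subalgebras of group factors}
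\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a finitely generated group $\G$ has the rapid decay property, then every abelian subalgebra of its von Neumann algebra $W^*(\G)$ is weakly compact in the sense of Ozawa and Popa. No approximation property is needed. It follows that the factor of an $\widetilde A_2$ group, linear or not, has no Cartan subalgebra. It also follows that $W^*(\SL_3(\ZZ))$ does not embed, even with infinite index, in the factor of a cocompact lattice of $\SL_3(\RR)$.
\end{abstract}

\maketitle

\section*{Introduction}

Suppose first that $\G$ is a free group of finite rank at least two, so that its Cayley graph is a homogeneous tree. Write $W^*(\G)$ for its group von Neumann algebra. If $A$ is an abelian von Neumann subalgebra of a finite von Neumann algebra $(M,\tau)$, let $N(A)$ be the group of unitaries $w\in M$ with $wAw^*=A$. A maximal abelian subalgebra, or {\it masa}, is {\it singular} if $N(A)''=A$ and is a {\it Cartan subalgebra} if $N(A)''=M$.

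Voiculescu \cite{voi} proved that the factor of a free group has no Cartan subalgebra. Ozawa and Popa \cite{op} later found a proof in two steps, which are linked by the following notion. For $w\in N(A)$ let $\sigma_w$ be the unitary operator on $L^2(A)$ which extends $a\mapsto waw^*$.

\begin{definition}[{\cite[\S3]{op}, \cite[\S4]{oz}}]\label{wc}
The subalgebra $A$ is {\it weakly compact} in $M$ if there is a state $\rho$ on $\cB(L^2(A))$ which agrees with $\tau$ on $A$, and which is invariant under conjugation by the unitaries of $A$ and by the operators $\sigma_w$, $w\in N(A)$.
\end{definition}

The first step shows that weak compactness is automatic. It rests on approximating the identity map of $M$ by finite rank maps with uniformly bounded completely bounded norms \cite[Theorem 3.5]{op}, \cite[Theorem B]{oz}. For $M=W^*(\G)$ this hypothesis is the {\it weak amenability} of $\G$. The second step uses freeness to show that a diffuse weakly compact subalgebra has a small normalizer.

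Now replace the tree by a locally finite affine building $\triangle$ of type $\widetilde A_2$ and order $q\ge2$. An {\it $\widetilde A_2$ group} is a group $\G$ of type rotating automorphisms which is simply transitive on the vertices of $\triangle$ \cite{cmsz}. We identify $\G$ with the vertex set. The neighbours of $e$ form a generating set $P\cup P^{-1}$, and the link of $e$ is the incidence graph of a projective plane of order $q$, with points $P$ and lines $P^{-1}$. The word length is written $|g|$. Some of these groups are lattices in algebraic groups over local fields. Those whose building is not a Bruhat--Tits building have no linear representation with infinite image \cite{bcl}.

Robertson and Steger \cite[Theorem 2.8]{rs} showed that a subgroup $\G_0\cong\ZZ^2$ generated by three commuting elements of $P$ gives a singular masa of $W^*(\G)$. Such a subgroup is the vertex set of an apartment. Their idea is that square summability forces a normalizing unitary to respect this apartment up to bounded error, and that the sectors of the apartment then determine it exactly.

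For an arbitrary masa, the second step of Ozawa and Popa is known to survive in dimension two. Boutonnet, Ioana and Peterson \cite[Theorem 1.4]{bip} proved that the von Neumann algebra of a {\it properly proximal} group has no weakly compact Cartan subalgebra, and Horbez, Huang and L\'ecureux \cite{hhl} proved that lattices of affine buildings are properly proximal. To remove the words ``weakly compact'', \cite[Theorem 1.5]{bip} assumes weak amenability. But an $\widetilde A_2$ group is never weakly amenable \cite{lsw}. These results leave the following question unanswered.

\medskip
{\it Problem: Is there a substitute for weak amenability, valid in higher rank, which makes abelian subalgebras weakly compact? In particular, is the factor of every $\widetilde A_2$ group without Cartan subalgebras?}
\medskip

Both answers are affirmative. The substitute is the rapid decay property, and even its subexponential version suffices (Theorem \ref{main}). For an $\widetilde A_2$ group, the normalizer of any diffuse abelian subalgebra then generates a subalgebra of infinite index (Theorem \ref{A2}). Given an abelian subalgebra, we construct a family of vectors in $l^2(\G)$. For the masa $W^*(\G_0)$ of \cite{rs} these vectors are supported exactly on the apartment (Example \ref{apartment}). In general they are almost preserved by the normalizer, and sectors carry this information to the boundary.

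Theorem \ref{main} also gives an obstruction to embeddings. The factor $W^*(\SL_3(\ZZ))$ embeds in no amplification of the factor of a cocompact lattice of $\SL_3(\RR)$ (Theorem \ref{embed}). The recent preprint \cite{oai} describes the bifinite correspondences between factors of such lattices, and so covers inclusions of finite index. Here the index is unrestricted.

Unlike \cite[Theorem B]{oz}, which applies to all amenable subalgebras, our theorem concerns abelian subalgebras only.

Throughout, $L_x$ and $R_x$ denote left and right multiplication by $x\in M$ on $L^2(M)$. Subalgebras contain the identity unless we say otherwise. For buildings we refer to \cite{bro}, and for CAT(0) spaces to \cite{bh}.

\section{Some filtrations of finite von Neumann algebras}

In this section and the next, $\tau$ is a faithful normal finite trace on $M$, not necessarily normalized, and $\|x\|_2=\tau(x^*x)^{1/2}$.

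\begin{definition}
A {\it subexponential filtration} of $M$ is a sequence $V_0\subset V_1\subset\cdots$ of finite dimensional self-adjoint subspaces of $M$, with $1\in V_0$, which satisfies two conditions.

(I) $V_kV_l\subset V_{k+l}$, and the algebra $\cV=\bigcup_kV_k$ is weakly dense in $M$.

(II) There are constants $c_k\ge1$ with $k^{-1}\log c_k\to0$ such that $\|x\|\le c_k\|x\|_2$ for all $x\in V_k$.
\end{definition}

Filtrations with norm inequalities of this kind appear in \cite{or} and \cite{hkr}. Subexponential bounds are studied in \cite{kpt}.

\begin{example}\label{groups}
Let $\G$ be finitely generated, and let $V_k\subset W^*(\G)$ be spanned by the group elements of length at most $k$. If (II) holds, $\G$ is said to have {\it subexponential decay}. The {\it rapid decay} property means that $c_k$ may be taken to be a polynomial in $k$. Every $\widetilde A_2$ group has rapid decay, by a theorem of Ramagge, Robertson and Steger \cite{rrs}. So does every cocompact lattice of $\SL_3(\RR)$ or $\SL_3(\CC)$, by a theorem of Lafforgue \cite{laf}.
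\end{example}

\begin{example}\label{matrices}
If $(V_k)$ is a subexponential filtration of $M$, then $(M_n(V_k))$ is one of $M_n(M)$, with the trace $\operatorname{Tr}\otimes\tau$. This follows from the inequality $\|X\|^2\le\sum_{i,j}\|X_{ij}\|^2$.
\end{example}

A measure preserving action on a standard probability space $Z$ is {\it compact} if the finite dimensional invariant subspaces of $L^2(Z)$ have dense span.

\begin{lemma}\label{compact}
If $\G$ has subexponential decay and its action on $Z$ is ergodic and compact, then $L^\infty(Z)\rtimes\G$ has a subexponential filtration.
\end{lemma}

{\sc Proof:} If $f_1,\dots,f_d$ is an orthonormal basis of an invariant subspace of $L^2(Z)$, then $\sum|f_i|^2$ is invariant, and so equals $d$. Thus $\|f_i\|_\infty\le\sqrt d$.

Choose nonzero finite dimensional invariant subspaces $E_1,E_2,\dots$, closed under complex conjugation, with dense span. Give $E_j$ the weight $(\dim E_1+\dots+\dim E_j)^2$. Let $W_k$ be spanned by $1$ and the products of elements of the $E_j$ of total weight at most $k$. These products are polynomials of degree at most $k$ in at most $\sqrt k$ commuting variables, so $d_k=\dim W_k\le(k+1)^{\sqrt k}$.

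Let $V_k$ be spanned by the elements $fu_g$ with $f\in W_k$ and $|g|\le k$, where the $u_g$ are the canonical unitaries. Since $W_k$ is invariant, $V_k$ is self-adjoint and (I) holds. Write $x\in V_k$ as $\sum f_ia_i$, where $(f_i)$ is an orthonormal basis of $W_k$ and each $a_i$ is a combination of the $u_g$ with $|g|\le k$. Then $\|x\|_2^2=\sum\|a_i\|_2^2$. If $c_k$ are the constants for $\G$, we obtain
$$\|x\|\le\sqrt{d_k}\,c_k\sum_i\|a_i\|_2\le d_kc_k\|x\|_2,$$
which gives (II).
\qed
\bigskip

Fix a subexponential filtration of $M$. Let $\fA$ be the norm closure of $\cV$, a separable $C^*$-algebra. Let $Q_k$ be the projection of $L^2(M)$ onto $V_k\ominus V_{k-1}$, where $V_k=0$ for $k<0$. For $\e>0$ put
$$D_\e=\sum_{k\ge0}e^{\e k}Q_k .$$
The domain $H_\e$ of $D_\e$ is a separable Hilbert space under the norm $|x|_\e=\|D_\e x\|_2$. By (II) and the Cauchy--Schwarz inequality, $\sum_kQ_kx$ converges in operator norm when $x\in H_\e$. Therefore
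\begin{equation}\label{sobolev}
H_\e\subset\fA,\qquad \|x\|\le C_\e|x|_\e,\qquad\text{where } C_\e^2=\sum_kc_k^2e^{-2\e k}.
\end{equation}
This is our only use of (II), and the size of $C_\e$ will not matter.

Call a unitary {\it smooth} if it has the form $e^{ih}$ with $h=h^*\in\cV$. For self-adjoint $h,h'\in M$ we have $\|e^{ih}-e^{ih'}\|_2\le\|h-h'\|_2$. Hence the smooth unitaries are $\|\cdot\|_2$-dense in the unitary group of $M$.

\begin{lemma}\label{smooth}
Let $v$ be a smooth unitary and let $T$ be $L_v$ or $R_v$. Then $TH_\e\subset H_\e$, and $\|D_\e TD_\e^{-1}-T\|\to0$ as $\e\to0$.
\end{lemma}

{\sc Proof:} We have $T=e^{iS}$, where $S$ is $L_h$ or $R_h$ and $h=h^*\in V_l$ for some $l$. By (I) and the self-adjointness of $S$, we have $Q_{k+j}SQ_k=0$ when $|j|>l$. Thus $S=\sum_{|j|\le l}S_j$, where $S_j=\sum_kQ_{k+j}SQ_k$ has norm at most $\|h\|$. Put $S^{(\e)}=\sum_{|j|\le l}e^{\e j}S_j$. Then $SD_\e^{-1}=D_\e^{-1}S^{(\e)}$, and so $TD_\e^{-1}=D_\e^{-1}\exp(iS^{(\e)})$. The bounded operator $D_\e^{-1}$ has range $H_\e$, and $S^{(\e)}\to S$ in norm. Both assertions follow.
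\qed

\section{The vector attached to a state}

We now associate a unit vector of $L^2(M)$ to each state of $\fA$. A normalizing unitary can be approximated by smooth ones only in the norm $\|\cdot\|_2$, and at no definite rate. So it is essential that the vector should depend continuously on the state, {\it uniformly in $\e$}.

We achieve this by maximizing a logarithm. In Banach lattices, maximizing $\int\vp\log x$ over a unit ball is the entropy method associated with Lozanovskii's factorization. Odell and Schlumprecht \cite{os} used it to construct uniformly continuous maps between unit spheres. What follows is a noncommutative variant of that idea.

Let $\cP_\e$ be the convex cone of positive invertible elements of $\fA$ which lie in $H_\e$. It contains $1$. For a state $\vp$ of $\fA$ define
$$F_\vp(x)=\vp(\log x)-\tfrac12|x|_\e^2\quad(x\in\cP_\e),\qquad m_\vp=\sup_{x\in\cP_\e}F_\vp(x).$$
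By (\ref{sobolev}), $F_\vp$ is continuous for the norm $|\cdot|_\e$, and $F_\vp(x)\le\log(C_\e|x|_\e)-\frac12|x|_\e^2$. Thus $m_\vp$ is finite. Say that $x$ is {\it $\delta$-optimal} for $\vp$ if $F_\vp(x)\ge m_\vp-\delta$.

The logarithm is operator monotone and operator concave. Concavity and the parallelogram law give
\begin{equation}\label{concave}
F_\vp\Big(\frac{x+y}2\Big)\ge\frac{F_\vp(x)+F_\vp(y)}2+\frac18|x-y|_\e^2 .
\end{equation}

\begin{lemma}\label{stable}
If $x$ is $\delta$-optimal for $\vp$ and $y$ is $\delta$-optimal for $\psi$, then
$$|x-y|_\e^2\le9\big(\|\vp-\psi\|+\delta\big).$$
\end{lemma}

{\sc Proof:} Put $d=|x-y|_\e$, $x'=(2x+y)/3$ and $y'=(x+2y)/3$. Then $x'$ is the midpoint of $x$ and $y'$, and $|x-y'|_\e=2d/3$. Since $F_\vp(x)\ge F_\vp(y')-\delta$, inequality (\ref{concave}) gives
$$F_\vp(x')-F_\vp(y')\ge\frac{d^2}{18}-\frac\delta2 .$$
In the same way $F_\psi(y')-F_\psi(x')\ge d^2/18-\delta/2$. When these inequalities are added, the quadratic terms on the left cancel, leaving
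$$(\vp-\psi)(\log x'-\log y')\ge\frac{d^2}9-\delta .$$
Now $\frac12y'\le x'\le2y'$. Operator monotonicity gives $\|\log x'-\log y'\|\le\log2<1$, and the result follows.
\qed
\bigskip

Taking $\psi=\vp$, we see that all maximizing sequences for $F_\vp$ converge in $H_\e$ to the same element $x_\vp$, which need not be invertible. Define
$$\eta_\e(\vp)=D_\e x_\vp\in L^2(M).$$
Lemma \ref{stable} shows that, for every $\e>0$,
\begin{equation}\label{holder}
\|\eta_\e(\vp)-\eta_\e(\psi)\|_2^2\le9\|\vp-\psi\| .
\end{equation}

\begin{lemma}\label{unit}
Each $\eta_\e(\vp)$ is a unit vector, and the map $\eta_\e$ is Borel for the weak* topology on the state space.
\end{lemma}

{\sc Proof:} For $r>0$ we have $F_\vp(rx)=F_\vp(x)+\log r-\frac12(r^2-1)|x|_\e^2$. Along a maximizing sequence this gives $\log r\le\frac12(r^2-1)|x_\vp|_\e^2$. The two sides agree at $r=1$, so their derivatives agree there too. Thus $|x_\vp|_\e=1$.

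Let $(y_j)$ be a dense sequence in $\cP_\e$. Then $m_\vp=\sup_jF_\vp(y_j)$ is a Borel function of $\vp$. The first $y_j$ which is $1/n$-optimal for $\vp$ is therefore a Borel function of $\vp$, and it converges to $x_\vp$ as $n\to\infty$.
\qed
\bigskip

For a unitary $v\in\fA$, let $v\cdot\vp$ be the state $y\mapsto\vp(v^*yv)$.

\begin{lemma}\label{equivariant}
If $v$ is a smooth unitary, then
$$\lim_{\e\to0}\ \sup_\vp\|\eta_\e(v\cdot\vp)-v\,\eta_\e(\vp)\,v^*\|_2=0 .$$
\end{lemma}

{\sc Proof:} Let $U=L_vR_{v^*}$, and let $\kappa$ be the larger of the two numbers $\|D_\e U^{\pm1}D_\e^{-1}-U^{\pm1}\|$. By Lemma \ref{smooth}, $U$ maps $\cP_\e$ onto itself and $\kappa\to0$ as $\e\to0$. Put $\kappa'=\kappa+\kappa^2/2$. Since $\log(vxv^*)=v(\log x)v^*$ and $|vxv^*|_\e\le(1+\kappa)|x|_\e$, we have
$$F_{v\cdot\vp}(vxv^*)\ge F_\vp(x)-\kappa'|x|_\e^2\qquad(x\in\cP_\e).$$
Apply this to a maximizing sequence $(x_n)$ for $F_\vp$. As $|x_n|_\e\to1$, we get $m_{v\cdot\vp}\ge m_\vp-\kappa'$. The same argument with $v^*$ gives $m_\vp\ge m_{v\cdot\vp}-\kappa'$. So for any $\delta>2\kappa'$ the elements $vx_nv^*$ are eventually $\delta$-optimal for $v\cdot\vp$. By Lemma \ref{stable},
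$$|vx_\vp v^*-x_{v\cdot\vp}|_\e^2\le18\kappa' .$$
Also $\|D_\e(vx_\vp v^*)-v\eta_\e(\vp)v^*\|_2\le\kappa$. The supremum in the statement is therefore at most $\kappa+\sqrt{18\kappa'}$.
\qed
\bigskip

The next lemma says that an element which almost annihilates $\vp$ also almost annihilates $\eta_\e(\vp)$.

\begin{lemma}\label{local}
Let $K$ be a norm compact subset of the closed unit ball of $\fA$. Then
$$\|b\,\eta_\e(\vp)\|_2\le6\,\vp(b^*b)^{1/4}+o(1)\qquad(\e\to0),$$
uniformly over $b\in K$ and all states $\vp$.
\end{lemma}

{\sc Proof:} If $b$ is replaced by $b'$, the left side changes by at most $\|b-b'\|$, and $\vp(b^*b)^{1/4}$ changes by at most $\|b-b'\|^{1/2}$. So it is enough to treat a single $b\in\cV$ with $\|b\|\le1$.

Apply the whole construction to $M_2(M)$, filtered as in Example \ref{matrices}. The operator $D_\e$ then acts entry by entry. Let $\widetilde\vp(X)=\vp(X_{11})$. We claim that
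\begin{equation}\label{corner}
\eta_\e(\widetilde\vp)=\eta_\e(\vp)\oplus0 .
\end{equation}
Let $s=1\oplus(-1)$. Then $s\cdot\widetilde\vp=\widetilde\vp$ and $(X+sXs)/2=X_{11}\oplus X_{22}$. For positive invertible $X$, operator concavity gives $\widetilde\vp(\log X)\le\vp(\log X_{11})$. Hence $m_{\widetilde\vp}\le m_\vp$. On the other hand, if $(x_n)$ is maximizing for $F_\vp$, then $F_{\widetilde\vp}(x_n\oplus n^{-1}1)\to m_\vp$. So $(x_n\oplus n^{-1}1)$ is maximizing for $F_{\widetilde\vp}$, which proves (\ref{corner}).

Now put
$$h=\begin{pmatrix}0&b^*\\ b&0\end{pmatrix},\qquad v=e^{ih},\qquad\eta=\eta_\e(\vp).$$
Since $|v-1|^2\le h^2=b^*b\oplus bb^*$, we have $\|v\cdot\widetilde\vp-\widetilde\vp\|\le2\vp(b^*b)^{1/2}$. By (\ref{holder}), (\ref{corner}) and Lemma \ref{equivariant},
$$\|v(\eta\oplus0)v^*-\eta\oplus0\|_2\le\sqrt{18}\,\vp(b^*b)^{1/4}+o(1),$$
uniformly in $\vp$. Multiplying on the left by $0\oplus1$ and on the right by $v$ shows that the left side is at least $\|v_{21}\eta\|_2$. The power series for $e^{ih}$ gives
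$$v_{21}^*v_{21}=\sin^2|b|\ge(\sin1)^2\,b^*b .$$
Since $\sqrt{18}<6\sin1$, the proof is complete.
\qed

\begin{example}\label{apartment}
Let $\G$ be an $\widetilde A_2$ group with three distinct commuting generators $a,b,c\in P$. Then $abc=e$, and $\G_0=\langle a,b\rangle\cong\ZZ^2$ is the vertex set of an apartment \cite[\S1]{rs}. A character $\chi$ of $\G_0$, extended by zero to $\G$, defines a state $\vp$ of $\fA=C_r^*(\G)$. Put $N^2=\sum_{g\in\G_0}e^{-2\e|g|}$ and
$$x=N^{-1}\sum_{g\in\G_0}e^{-2\e|g|}\,\overline{\chi(g)}\,\delta_g .$$
Since $2|a^ib^j|=|i|+|j|+|i-j|$, the function $e^{-2\e|g|}$ is positive definite on $\G_0$, and so $x\ge0$. For any $y\in\cP_\e$ we have $\vp(\log y)\le\log\vp(y)\le\log(N|y|_\e)$, so $m_\vp\le\log N-\frac12$. As $\vp$ is multiplicative on $C_r^*(\G_0)$, this bound is approached along the sequence $x+1/n$. Therefore
$$\eta_\e(\vp)=N^{-1}\sum_{g\in\G_0}e^{-\e|g|}\,\overline{\chi(g)}\,\delta_g ,$$
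and the support of this vector is the apartment.
\end{example}

\section{Weak compactness of abelian subalgebras}

From now on $\tau(1)=1$. Let $M$ have a subexponential filtration and let $A$ be an abelian von Neumann subalgebra. As $L^2(M)$ is separable, we may write $A=L^\infty(X,\mu)$, where $(X,\mu)$ is a standard probability space and $\tau$ is integration against $\mu$. Let $E_A$ be the trace preserving conditional expectation onto $A$. Since $\fA$ is separable, there is a Borel family $(\vp_t)_{t\in X}$ of states of $\fA$ such that, for each $y\in\fA$,
$$\vp_t(y)=E_A(y)(t)\quad\text{for almost every }t .$$
By Lemma \ref{unit}, the formula
$$\zeta_\e(t)=\eta_\e(\vp_t)$$
defines a unit vector $\zeta_\e$ of $L^2(X;L^2(M))=L^2(A)\otimes L^2(M)$.

\begin{lemma}\label{field}
Let $v$ be a smooth unitary, let $w\in N(A)$, and let $u$ be a unitary of $A$. Then

{\rm(i)} $\displaystyle\limsup_{\e\to0}\|(\sigma_w\otimes L_vR_{v^*})\zeta_\e-\zeta_\e\|^2\le18\|v-w\|_2$;

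{\rm(ii)} $\displaystyle\limsup_{\e\to0}\|(u\otimes L_{v^*})\zeta_\e-\zeta_\e\|^2\le72\|v-u\|_2$.
\end{lemma}

{\sc Proof:} (i) Let $\theta$ be the measure preserving automorphism of $X$ such that $waw^*=a\circ\theta^{-1}$ for $a\in A$. For $y\in\fA$ we have $E_A(w^*yw)=w^*E_A(y)w=E_A(y)\circ\theta$. So, almost everywhere,
$$\vp_{\theta t}(y)-(v\cdot\vp_t)(y)=E_A\big((w-v)^*yw+v^*y(w-v)\big)(t).$$
Apply the Cauchy--Schwarz inequality for $E_A$, and let $y$ run through a countable dense subset of the unit ball of $\fA$. This gives
$$\|\vp_{\theta t}-v\cdot\vp_t\|\le2\,E_A(|w-v|^2)(t)^{1/2}$$
for almost every $t$. By (\ref{holder}),
$$\int_X\|\zeta_\e(\theta t)-\eta_\e(v\cdot\vp_t)\|_2^2\,d\mu(t)\le18\|w-v\|_2 .$$
By Lemma \ref{equivariant}, $\eta_\e(v\cdot\vp_t)-v\zeta_\e(t)v^*\to0$ uniformly in $t$. Since $v\zeta_\e(t)v^*$ is the value of $(\sigma_w\otimes L_vR_{v^*})\zeta_\e$ at $\theta t$, this proves (i).

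(ii) Apply Lemma \ref{local} to $K=\{(v-z1)/2:z\in\CC,\ |z|=1\}$. Uniformly in $t$,
$$\|(v-u(t)1)\zeta_\e(t)\|_2^2\le72\,\vp_t\big(|v-u(t)1|^2\big)^{1/2}+o(1).$$
Moreover, almost everywhere,
$$\vp_t\big(|v-u(t)1|^2\big)=2-2\operatorname{Re}\big(\overline{u(t)}\vp_t(v)\big)=E_A(|v-u|^2)(t).$$
Integration over $X$ gives (ii).
\qed

\begin{theorem}\label{main}
If $M$ has a subexponential filtration, then every abelian von Neumann subalgebra $A$ is weakly compact in $M$. In particular this holds for $M=W^*(\G)$ whenever $\G$ is a finitely generated group with rapid decay.
\end{theorem}

{\sc Proof:} Let $\rho$ be a weak* cluster point, as $\e\to0$, of the states
$$\rho_\e(T)=\langle(T\otimes1)\zeta_\e,\zeta_\e\rangle,\qquad T\in\cB(L^2(A)).$$
Each $\zeta_\e(t)$ is a unit vector, so $\rho$ agrees with $\tau$ on $A$.

Let $U$ be a unitary of $A$ or one of the operators $\sigma_w$, and let $\delta>0$. By Lemma \ref{field} and the density of the smooth unitaries, there is a unitary operator $W$ on $L^2(M)$ with
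$$\limsup_{\e\to0}\|(U\otimes W)\zeta_\e-\zeta_\e\|\le\delta .$$
Now $(U\otimes W)^*(T\otimes1)(U\otimes W)=U^*TU\otimes1$. Hence $|\rho(U^*TU)-\rho(T)|\le2\delta\|T\|$. This inequality does not involve $W$, and $\delta$ is arbitrary. Therefore $\rho(U^*TU)=\rho(T)$.
\qed

\begin{remark}\label{amplify}
The conclusion passes to every {\it amplification} $pM_n(M)p$, where $p$ is a nonzero projection of $M_n(M)$ and the trace is normalized. For if $A\subset pM_n(M)p$ is abelian, then $A\oplus\CC(1-p)$ is weakly compact in $M_n(M)$, by Example \ref{matrices} and the theorem. It is normalized by $w+(1-p)$ whenever $w$ normalizes $A$ in $pM_n(M)p$. It remains to restrict the resulting state to the corner $\cB(L^2(A))$ and to normalize it.
\end{remark}

\section{Normalizers in the factor of an $\widetilde A_2$ group}

Let $\G$ be an $\widetilde A_2$ group. We need some standard geometry of its building $\triangle$, which we give the CAT(0) metric with edges of length one.

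Direct each edge from $g$ to $gx$, where $x\in P$. These directions are preserved by $\G$. A sector has a {\it positive} wall, whose edges point away from the base vertex, and a {\it negative} wall. Two sectors are equivalent if they have a common subsector. Each class $\omega$ contains exactly one sector $S_g(\omega)$ based at a given vertex $g$. The endpoints $y_+(\omega)$ and $y_-(\omega)$ of its walls in the visual boundary do not depend on $g$.

Let $Y$ be the set of all such endpoints, that is, the vertex set of the spherical building at infinity. It is a compact $\G$-invariant subset of the visual boundary. The ray from $e$ to a point of $Y$ runs along edges, and two points are close when their rays have a long common initial segment.

Every vertex $g$ lies in some sector $S_e(\omega)$. Its coordinates $m=m(g)$ and $n=n(g)$ along the positive and negative walls do not depend on $\omega$, and $|g|=m+n$. The first $m$ edges of the positive wall and the first $n$ edges of the negative wall are also independent of $\omega$. They are two sides of the parallelogram which is the combinatorial convex hull of $e$ and $g$.

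For $f\in C(Y)$ and $e\ne g\in S_e(\omega)$, put
$$f[g,\omega]=\frac{m(g)f(y_+(\omega))+n(g)f(y_-(\omega))}{|g|}.$$
Choose one such class $\omega_g$ for each $g\ne e$, and let $\widetilde f(g)=f[g,\omega_g]$. Let $\widetilde f(e)$ be the value of $f$ at some fixed point of $Y$. Then $f\mapsto\widetilde f$ is a positive unital linear map from $C(Y)$ to $l^\infty(\G)$.

The next two lemmas are a concrete form of the proper proximality proved in \cite{hhl}.

\begin{lemma}\label{sectors}
Let $f\in C(Y)$ and $s\in\G$, and put $f_s(y)=f(sy)$. As $|g|\to\infty$,
$$\widetilde f(gs)-\widetilde f(g)\to0\qquad\text{and}\qquad\widetilde f(sg)-\widetilde{f_s}(g)\to0 .$$
\end{lemma}

{\sc Proof:} Let $\alpha_k$ be the supremum of $|f(y)-f(y')|$ over pairs of points whose rays from $e$ share their first $k$ edges. Then $\alpha_k\to0$. If $g\in S_e(\omega)$ has coordinates $(m,n)$, then
$$|f[g,\omega]-\widetilde f(g)|\le\frac{m\alpha_m+n\alpha_n}{m+n},$$
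and this tends to zero as $m+n\to\infty$. So we may compute with any convenient sector. By induction on $|s|$ we may also assume that $s$ is adjacent to $e$.

Take an apartment containing $e$ and the edge $\{g,gs\}$. One of its six sectors based at $e$, say $S_e(\omega)$, contains that edge. The coordinates of $g$ and $gs$ differ by at most one, so $f[gs,\omega]-f[g,\omega]=O(1/|g|)$.

Next take an apartment containing $sg$ and the edge $\{e,s\}$. One of its sectors based at $sg$ contains that edge. Let $\omega$ be the class of the opposite sector in this apartment. Then $sg$ lies in both $S_e(\omega)$ and $S_s(\omega)$, with coordinates which differ by at most one. Its coordinates in $S_s(\omega)$ are those of $g$ in $S_e(s^{-1}\omega)$. Hence $f[sg,\omega]-f_s[g,s^{-1}\omega]=O(1/|g|)$.
\qed

\begin{lemma}\label{nomeasure}
There is no $\G$-invariant probability measure on $Y$.
\end{lemma}

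{\sc Proof:} For $y\in Y$ let $r_y$ be the ray from $e$ to $y$, and let
$$\beta_y(g)=\lim_{k\to\infty}\big(d(g,r_y(k))-k\big)$$
be its Busemann function. This is continuous in $y$, and $\beta_y(gh)=\beta_y(g)+\beta_{g^{-1}y}(h)$. If $\nu$ were an invariant probability measure, then $g\mapsto\int\beta_y(g)\,d\nu(y)$ would be a homomorphism from $\G$ to $\RR$. Its sum over $P\cup P^{-1}$ would be zero.

Fix $y$. If $s\in P\cup P^{-1}$ is at distance $j$ from $r_y(1)$ in the link of $e$, then the edge $\{e,s\}$ makes the angle $j\pi/3$ with $r_y$. The CAT(0) law of cosines gives $\beta_y(s)\ge-\cos(j\pi/3)$. For $j=0,1,2,3$ the number of such $s$ is $1$, $q+1$, $q^2+q$, $q^2$ respectively. Therefore
$$\sum_{s\in P\cup P^{-1}}\beta_y(s)\ge-1-\frac{q+1}2+\frac{q^2+q}2+q^2=\frac32(q^2-1)>0 .$$
Integration against $\nu$ gives a contradiction.
\qed
\bigskip

We say that a von Neumann subalgebra $B\subset M$ has {\it finite index} if there are $z_1,\dots,z_r\in M$ such that $x=\sum_iz_iE_B(z_i^*x)$ for all $x\in M$. For subfactors this is equivalent to finiteness of the Jones index. In the following proof, the passage from weak compactness to an invariant measure is the method of \cite{bip}, which builds on \cite{bc}.

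\begin{theorem}\label{A2}
Let $\G$ be an $\widetilde A_2$ group and let $A$ be a diffuse abelian von Neumann subalgebra of $W^*(\G)$. Then $N(A)''$ has infinite index in $W^*(\G)$. In particular $W^*(\G)$ has no Cartan subalgebra.
\end{theorem}

{\sc Proof:} Write $M=W^*(\G)$ and $B=N(A)''$. By Example \ref{groups} and Theorem \ref{main} there is a state $\rho$ as in Definition \ref{wc}. Its restriction to the compact operators is given by a trace class operator which commutes with $A$. Since $A$ is diffuse, this operator is zero.

Let $e_A$ be the projection of $l^2(\G)$ onto $L^2(A)$, and put $\Phi(T)=\rho(e_ATe_A)$ for $T\in\cB(l^2(\G))$. The state $\Phi$ vanishes on the compact operators. It satisfies $\Phi(L_x)=\Phi(R_x)=\tau(x)$ for $x\in M$, and it is invariant under conjugation by $L_wR_{w^*}$ for $w\in N(A)$.

Let $\cC$ be the $C^*$-algebra of operators on $l^2(\G)$ whose commutator with $R_x$ is compact for every $x\in C_r^*(\G)$. It contains $L_M$. By Lemma \ref{sectors} it also contains each $\widetilde f$, acting by multiplication. If $T\in\cC$ and $v$ is a smooth unitary, then $\Phi(R_v^*TR_v)=\Phi(T)$. For any unitary $u\in M$, the Cauchy--Schwarz inequality gives
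$$|\Phi(R_u^*TR_u)-\Phi(R_v^*TR_v)|\le2\|T\|\,\|u-v\|_2 .$$
Hence $\Phi(R_u^*TR_u)=\Phi(T)$ as well. Apply this to $L_w^*TL_w\in\cC$ and $u=w^*$, where $w\in N(A)$. We find that $\Phi(L_w^*TL_w)=\Phi(T)$ for all $T\in\cC$. Replacing $T$ by $L_wT$, and using linearity and the Cauchy--Schwarz inequality once more, we obtain
\begin{equation}\label{central}
\Phi(TL_x)=\Phi(L_xT)\qquad(T\in\cC,\ x\in B).
\end{equation}

Suppose that $B$ has finite index, with $z_1,\dots,z_r$ as above. Write $x$ in place of $L_x$, and put $\Psi(T)=\sum_i\Phi(z_i^*Tz_i)$. This is a positive functional on $\cC$ which vanishes on the compact operators, and $\Psi(1)>0$. For $x\in M$, equation (\ref{central}) gives
\begin{align*}
\Psi(Tx)&=\sum_{i,j}\Phi\big(z_i^*Tz_jE_B(z_j^*xz_i)\big)=\sum_{i,j}\Phi\big(E_B(z_j^*xz_i)z_i^*Tz_j\big)\\
&=\sum_j\Phi(z_j^*xTz_j)=\Psi(xT).
\end{align*}
By Lemma \ref{sectors}, $L_s^*\widetilde fL_s-\widetilde{f_s}$ is compact for each $s\in\G$. Thus $f\mapsto\Psi(\widetilde f)/\Psi(1)$ is a $\G$-invariant state of $C(Y)$, contrary to Lemma \ref{nomeasure}.

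The last assertion follows because $M$ is diffuse, and so every masa of $M$ is diffuse.
\qed
\bigskip

For other groups we may quote \cite[Theorem 1.4]{bip}. It states that if $\G$ is properly proximal then $W^*(\G)$ has no weakly compact Cartan subalgebra. It also states that, for a free ergodic probability measure preserving action of $\G$ on $Z$, any weakly compact Cartan subalgebra of $L^\infty(Z)\rtimes\G$ is unitarily conjugate to $L^\infty(Z)$. Theorem \ref{main} and Lemma \ref{compact} therefore give the following.

\begin{corollary}\label{proximal}
Let $\G$ be any finitely generated properly proximal group with subexponential decay. Then $W^*(\G)$ has no Cartan subalgebra. For every free ergodic compact action of $\G$ on $Z$, the algebra $L^\infty(Z)$ is the only Cartan subalgebra of $L^\infty(Z)\rtimes\G$, up to unitary conjugacy.
\end{corollary}

\section{Subfactors}

Theorem \ref{main} applies to abelian subalgebras which are neither maximal nor regular. It therefore restricts the subfactors of $M$.

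\begin{proposition}\label{mean}
Let $M$ have a subexponential filtration. Let $\Lambda$ be a countable i.c.c.\ group with an abelian normal subgroup $\Lambda_0$. If $W^*(\Lambda)$ is isomorphic to a von Neumann subalgebra of an amplification of $M$, then $l^\infty(\Lambda_0)$ has a mean which is invariant under translation by $\Lambda_0$ and conjugation by $\Lambda$.
\end{proposition}

{\sc Proof:} Since $W^*(\Lambda)$ is a factor, the embedding preserves the normalized trace. By Remark \ref{amplify}, $A=W^*(\Lambda_0)$ is weakly compact. Restrict the state $\rho$ to the multiplication operators on $L^2(A)=l^2(\Lambda_0)$. The elements of $\Lambda_0\subset A$ act on $l^2(\Lambda_0)$ by translation, and the operators $\sigma_w$ with $w\in\Lambda$ act by conjugation.
\qed

\begin{theorem}\label{embed}
Let $\G$ be a finitely generated group with subexponential decay, for instance an $\widetilde A_2$ group or a cocompact lattice of $\SL_3(\RR)$ or $\SL_3(\CC)$. Then $W^*(\Lambda)$ embeds in no amplification of $W^*(\G)$ if $\Lambda$ is one of the following groups:

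{\rm(i)} $\ZZ^2\rtimes\SL_2(\ZZ)$;

{\rm(ii)} $\SL_n(\ZZ)$, where $n\ge3$;

{\rm(iii)} $(\ZZ/2\ZZ)\wr\Lambda_1$, where $\Lambda_1$ is countable and nonamenable.
\end{theorem}

{\sc Proof:} The groups in (i) and (iii) are i.c.c., so Proposition \ref{mean} applies to them. A translation invariant mean on an infinite group gives no mass to the identity.

In case (i) we would obtain an $\SL_2(\ZZ)$-invariant mean on $\ZZ^2\setminus\{0\}$, and hence an invariant probability measure on the real projective line. A probability measure invariant under a nontrivial unipotent matrix is concentrated at its fixed point. The upper and lower triangular unipotents have different fixed points, so this is impossible.

Case (ii) follows, because $\SL_n(\ZZ)$ contains the group in (i).

In case (iii), $\Lambda_1$ acts with finite stabilizers on the nonzero elements of $\bigoplus_{\Lambda_1}\ZZ/2\ZZ$. An invariant mean on this set would make $\Lambda_1$ amenable.
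\qed

\begin{corollary}
Let $\G$ be as in Theorem \ref{embed} and let $n\ge3$. For every homomorphism $\pi$ from $\SL_n(\ZZ)$ to the unitary group of $W^*(\G)$, the algebra $\pi(\SL_n(\ZZ))''$ is a direct sum of matrix algebras.
\end{corollary}

{\sc Proof:} By Bekka's theorem \cite{bek}, an extreme character of $\SL_n(\ZZ)$ either comes from an irreducible representation of a finite quotient, or is a character of the centre extended by zero. There are only countably many of these. So $\tau\circ\pi$ is a countable convex combination of them, and $\pi(\SL_n(\ZZ))''$ is the direct sum of the corresponding factors. The standard copy of $\ZZ^2\rtimes\SL_2(\ZZ)$ meets the centre trivially. A summand of the second kind would therefore contain its group factor, contrary to Theorem \ref{embed}(i).
\qed

\begin{remark}
Let $\G$ be a cocompact lattice of $G=\SL_3(\RR)$ and let $\Lambda=\SL_3(\ZZ)$. The crossed product $L^\infty(G/\G)\rtimes\Lambda$ is an amplification of $L^\infty(G/\Lambda)\rtimes\G$, and it contains $W^*(\Lambda)$. By Proposition \ref{mean} and the proof of Theorem \ref{embed}, $L^\infty(G/\Lambda)\rtimes\G$ has no subexponential filtration. Thus compactness cannot be omitted from Lemma \ref{compact}. The same example shows that Theorem \ref{embed}(ii) cannot be proved by an argument which applies equally to all measure preserving crossed products by $\G$.
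\end{remark}

\begin{remark}
Ozawa \cite[\S4]{oz} observed that a type $II_1$ factor of the form $A\rtimes\Lambda$, with $A$ diffuse and weakly compact, does not have property (T). Consequently, if $\G$ has subexponential decay, then no type $II_1$ subfactor of $W^*(\G)$ with property (T) arises from the group measure space construction. This applies to $W^*(\G)$ itself when $\G$ is an infinite i.c.c.\ group with property (T), and it needs no proximality hypothesis.
\end{remark}

\end{document}
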